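\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\CO}{C_{\OPT}}
\newcommand{\ZZ}{\mathbb{Z}_2}
\newcommand{\EE}{\mathbb{E}}

\title{A Near-Linear Constant-Factor Approximation for Cutting\\ a Surface of Arbitrary Genus into a Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an edge-weighted graph $G$ embedded on a surface, a cut graph is a subgraph of $G$ whose complement in the surface is a disk. We give a randomized algorithm that computes a $(4+\eps)$-approximation of the shortest cut graph in time $O(\eps^{-3}n\log^3(n/\eps))$, and a deterministic polynomial-time algorithm with ratio $2+\eps$. Neither the ratios nor the running times depend on the genus $g$. To our knowledge, the best previous polynomial-time ratio was the $O(\log^2 g)$ obtained by Erickson and Har-Peled in 2002.

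A constant is the best one can hope for, as we also prove that the problem is APX-hard. For the related multicut problem we show, under the Unique Games Conjecture, that planar graphs admit no $2.09$-approximation and are therefore strictly harder than trees.

Both algorithms are local searches. They rest on the observation that any two cut graphs cut each other into forests, which reduces their comparison to a basis exchange in relative homology.
\end{abstract}

\section{Introduction}

Many algorithms for graphs on surfaces begin by cutting the surface open. Let $G$ be a positively edge-weighted graph, cellularly embedded on a closed surface $S$ of Euler genus $g$, and let $T$ be a possibly empty set of $t$ vertices, called \emph{terminals}. A \emph{cut graph} is a subgraph of $G$ that contains $T$ and whose complement in $S$ is an open disk. The \textsc{Shortest Cut Graph} problem asks for a cut graph of minimum weight. For $g=0$ this is the planar Steiner tree problem. Surfaces with boundary are handled by contracting each boundary component to a terminal.

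The problem is a topological relative of \textsc{Multicut}, in which one deletes edges of minimum total weight so as to separate given pairs of terminals. Indeed, a cut graph meets every non-contractible closed curve, so in the universal cover it separates the lifts of any point outside it. The two problems have parallel histories. Both are polynomial when $g$ and $t$ are fixed~\cite{EH,CdV17}, and both are W[1]-hard parameterized by $g$~\cite{CCMM}. Both have fixed-parameter approximation schemes, due to Cohen-Addad and de Mesmay~\cite{CM} for cut graphs and to Cohen-Addad, Colin de Verdi\`ere, and de Mesmay~\cite{CCM} for multicuts.

These schemes are at least exponential in the genus, and it is natural to ask what can be done in polynomial time when the genus is large. For \textsc{Multicut} the embedding is then of no help, because every graph embeds on some surface. For \textsc{Shortest Cut Graph} the question is open: the known ratio is $O(\log^2 g)$~\cite{EH}, and even an approximation scheme has not been ruled out. We show that a constant ratio can be reached, in near-linear time.

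\begin{theorem}\label{T:main}
Let $G$ be a positively edge-weighted graph with $n$ vertices and edges, cellularly embedded on a surface of any genus, orientable or not, and let $T$ be a set of terminals. For every $\eps\in(0,1)$, a randomized algorithm computes in time $O(\eps^{-3}n\log^3(n/\eps))$ a cut graph whose expected weight is at most $4+\eps$ times the optimum.
\end{theorem}

With more time, the ratio can be halved.

\begin{theorem}\label{T:two}
In the same setting, for every fixed $\eps>0$, a deterministic polynomial-time algorithm computes a $(2+\eps)$-approximation of the shortest cut graph.
\end{theorem}

\paragraph*{Comparison with existing hardness results}
The known lower bounds for \textsc{Shortest Cut Graph} concern exact algorithms: it is NP-hard~\cite{EH}, and needs time $n^{\Omega(g/\log g)}$ under the Exponential Time Hypothesis~\cite{CCMM}. We add one approximation lower bound for each of the two parameters.

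\begin{enumerate}
\item \textbf{Dependence on the genus.} The constants in our theorems cannot be replaced by $1+\eps$. In particular, the dependence on $g$ in~\cite{CM} cannot be made polynomial unless $\mathrm P=\mathrm{NP}$.

\begin{theorem}\label{T:apx}
\textsc{Shortest Cut Graph} is APX-hard, even for unweighted graphs on orientable surfaces, without terminals.
\end{theorem}

\item \textbf{Dependence on the number of terminals.} In the plane, \textsc{Shortest Cut Graph} has an approximation scheme for any $t$~\cite{BKM}, whereas the scheme of~\cite{CCM} for \textsc{Multicut} is exponential in $t$. For unbounded $t$, planar \textsc{Multicut} has a constant-factor approximation~\cite{TV}. Trees admit ratio $2$, and this is optimal under the Unique Games Conjecture~\cite{GVY,KR}. We show that the ratio for trees does not extend to planar graphs.

\begin{theorem}\label{T:multicut}
Assuming the Unique Games Conjecture, it is NP-hard to approximate \textsc{Multicut} within any constant smaller than $44/21\approx2.095$, even on planar graphs of treewidth three.
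\end{theorem}
\end{enumerate}

\paragraph*{Comparison with existing algorithms}
The algorithm of Erickson and Har-Peled~\cite{EH} repeatedly cuts along short non-separating cycles and takes $O(g^2n\log n)$ time. Its ratio comes from a bound on the length of such a cycle relative to the optimum. The scheme of~\cite{CM} takes time $f(\eps,g)\,n^3$.

The problem becomes easy once the vertices of the cut graph are prescribed. Erickson and Whittlesey~\cite{EW} solved the case of one vertex, and Colin de Verdi\`ere~\cite{CdV10} the general case. The difficulty is therefore to decide where the cut graph should branch. We use their greedy algorithm as a subroutine.

\paragraph*{Overview of the strategy and of the techniques}
We start from a viewpoint used in~\cite{CCM}: once the surface is cut into a disk, an optimal solution falls apart into trees, and these can be computed as Steiner trees. There, the trees are guessed all at once, at a cost exponential in their number. We use them one at a time, to improve the graph along which the surface was cut.

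Let $C$ be the current cut graph and $\CO$ an optimal one. Every cycle of either graph meets the other. Thus, if $X$ is the set of their common vertices, both graphs become forests when split at $X$, and both generate the homology of $S$ relative to $X$. They can now be compared as one compares two Steiner trees with terminal set $X$ (Section~\ref{S:compare}). The set $X$ depends on $\CO$, but it appears only in the analysis. As long as $C$ is more than twice as heavy as $\CO$, some tree of $\CO$ can profitably replace some paths of $C$, and this leads to Theorem~\ref{T:two} (Section~\ref{S:two}).

To reach near-linear time we perform many exchanges at once, without searching for them. We pick a random length $\lambda$, chop $C$ into cells of length $\lambda$, delete half of the cells at random, and repair the result greedily (Section~\ref{S:completion}). The cells that we hope to replace contain no point of $X$, while the paths that replace them end in $X$. The two kinds of events are therefore independent, and a constant fraction of the exchanges available at scale $\lambda$ succeed together (Section~\ref{S:round}). Polylogarithmically many such rounds suffice (Section~\ref{S:alg}).

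Several ingredients come from the Steiner tree literature: exchange-based local search~\cite{IW,TZ}, the loss of a tree~\cite{KZ}, and the decomposition into small components~\cite{BD}. The reductions of Section~\ref{S:hard} can be read independently.

\paragraph*{General remarks}
We do not determine the best constant for either problem. Running times count arithmetic operations on weights at unit cost. A proof of the Unique Games Conjecture has recently been announced~\cite{UG}. We keep the conjecture as a hypothesis, and use it only in Theorem~\ref{T:multicut}.

\section{Preliminaries}

\subsection{Graphs, surfaces, and homology}

The graph $G=(V,E)$ may have loops and multiple edges. It is given with its combinatorial embedding, and $G^*$ denotes its dual. The weight $w$ of a walk counts edges with multiplicity.

All linear algebra is over $\ZZ$. A \emph{chain} is a set of edges, and its \emph{boundary} is the set of vertices of odd degree in it. A walk defines the chain of the edges that it uses an odd number of times. Two chains are \emph{homologous} if they differ by a sum of face boundaries. For a non-empty set $U\subseteq V$, let $Q(U)$ be the space of chains with boundary contained in $U$, up to homology. This is the relative homology group $H_1(S,U;\ZZ)$. By Euler's formula,
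\[ \dim Q(U)=|U|-1+g. \]
We have $Q(U)\subseteq Q(U')$ when $U\subseteq U'$.

\begin{lemma}\label{L:basic}\leavevmode
\begin{enumerate}
\item[(a)] A subgraph $H$ with non-empty vertex set $U\supseteq T$ is a cut graph if and only if its edges form a basis of $Q(U)$.
\item[(b)] Let $U\supseteq T$ be non-empty. If some walks with endpoints in $U$ span $Q(U)$, then their union with $U$ contains a cut graph.
\item[(c)] Every cycle of a cut graph contains a vertex of every other cut graph.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The edges of $H$ are independent if and only if no non-empty subset of them bounds a set of faces, that is, if and only if $S\setminus H$ is connected. In that case $S\setminus H$ has Euler characteristic $2-g-|U|+|E(H)|$. It is a disk exactly when this number is one, which means $|E(H)|=\dim Q(U)$.

(b) Let $H$ be this union. Any two vertices of $U$ form the boundary of a sum of the walks, so $H$ is connected. Hence a chain with boundary in $V(H)$ can be turned into a chain with boundary in $U$ by adding paths of $H$. It follows that the edges of $H$ span $Q(V(H))$. Extract a basis and apply~(a).

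(c) A cycle that avoids a cut graph lies in a disk, so it is homologous to zero. By~(a), a cut graph contains no such cycle.
\end{proof}

In particular, the cut graphs with vertex set $V$ are the complements of the spanning trees of $G^*$.

\subsection{Reduced cut graphs}

A cut graph is \emph{reduced} if all its vertices of degree one are terminals. To \emph{prune} a cut graph is to delete non-terminal vertices of degree one until it is reduced. We fix a shortest cut graph $\CO$, which is reduced, and denote its weight by $\OPT$.

We set aside two cases. If $g=0$ and $t\le1$, the problem is trivial. If $g=1$ and $t=0$, it asks for a shortest non-contractible cycle in the projective plane, which can be found exactly within the time bounds of both theorems~\cite{EH,CCE}. In all other cases, a reduced cut graph has an edge and at least one \emph{branch vertex}, meaning a terminal or a vertex of degree at least three. The branch vertices divide it into \emph{key paths}, whose two endpoints may coincide.

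\begin{lemma}\label{L:start}
In $O(n\log n)$ time, we can compute a reduced cut graph of weight at most $n\cdot\OPT$.
\end{lemma}
\begin{proof}
Let $H$ be the complement of a maximum spanning tree of $G^*$. Its edges form a minimum-weight basis of $Q(V)$. We return the result of pruning $H$.

Let $H_0$ consist of the edges of $H$ of weight at most $\OPT$. By the greedy property of minimum bases, every edge of $\CO$ is homologous to a chain of $H_0$. Thus $V(\CO)$ lies in one component $H'$ of $H_0$. By Lemma~\ref{L:basic}(c), every cycle of $H_0$ lies in $H'$, so all these chains lie in $H'$. Being connected, $H'$ then spans $Q(V(H'))$, and it is a cut graph. Both $H$ and $H'$ have $g$ independent cycles, so $H$ is $H'$ with trees attached. These trees contain no further terminal, and pruning removes them.
\end{proof}

\section{Comparing a cut graph with an optimal one}\label{S:compare}

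Let $C$ be a reduced cut graph. We put
\[ X=V(C)\cap V(\CO),\qquad U=X\cup\{\text{branch vertices of }C\}. \]
The set $X$ contains $T$. It is non-empty, by Lemma~\ref{L:basic}(c) if there is no terminal.

The vertices of $U$ divide $C$ into \emph{segments}. Each segment is contained in a key path and has no vertex of $X$ in its interior. By Lemma~\ref{L:basic}(a), an element $z$ of $Q(U)$ is represented by a unique chain of $C$, and this chain is a union of segments. So the segments form a basis of $Q(U)$. We write $z_s$ for the coordinate of $z$ on the segment $s$.

Next, split each vertex of $X$ in $\CO$ into copies of degree one. By Lemma~\ref{L:basic}(c), the result is a forest. We call its trees the \emph{pieces} of $\CO$. Since $\CO$ is reduced, the leaves of a piece are copies of vertices of $X$. A piece is either a single edge of $C$, or meets $C$ only at its leaves.

The following proposition is the only fact about $\CO$ that our algorithms use.

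\begin{proposition}\label{P:compare}
There is a set $N$ of segments with $w(N)\ge w(C)/2$ such that the vectors $(P_s)_{s\in N}$, where $P$ ranges over the leaf-to-leaf paths of the pieces, span $\ZZ^N$.
\end{proposition}
\begin{proof}
We first choose $N$, by the argument that bounds the loss of a Steiner tree~\cite{KZ}. By Lemma~\ref{L:basic}(c), the vertices of $U\setminus X$ and the segments between them form a forest. Root each of its trees. A vertex $v\in U\setminus X$ is incident to at least three segments, and at most one of them leads to its parent. Assign the others to $v$; they lead to children of $v$ or to $X$. No segment is assigned twice.

Let $L$ contain, for each such $v$, the lightest segment assigned to $v$, and let $N$ be the set of all other segments. Each $v$ has at least two assigned segments, so $w(L)\le w(C)/2$.

From any vertex of $U$, one reaches $X$ by following segments of $L$. Extend a segment $s\in N$ in this way at both ends. This gives an element of $Q(X)$ whose only non-zero coordinate in $N$ is $s$. Hence the map $z\mapsto(z_s)_{s\in N}$ from $Q(X)$ to $\ZZ^N$ is onto.

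It remains to see that the leaf-to-leaf paths span $Q(X)$. By Lemma~\ref{L:basic}(a), an element of $Q(X)$ is represented by a chain of $\CO$ with boundary in $X$. The restriction of this chain to a piece has its boundary among the leaves of the piece, so it is a sum of leaf-to-leaf paths.
\end{proof}

List the leaves of each piece in depth-first order, and call \emph{links} the paths between consecutive leaves. An edge of $\CO$ lies on at most two links, and every leaf-to-leaf path is a sum of links. This gives:

\begin{corollary}\label{C:links}
The links have their endpoints in $X$ and total weight at most $2\,\OPT$. The matrix $M=(P_s)$, with one row per link $P$ and one column per segment $s\in N$, has rank $|N|$.
\end{corollary}

\section{Completions}\label{S:completion}

Let $F$ be a non-empty subgraph of a cut graph, with $T\subseteq V(F)$. It may be disconnected and have isolated vertices. Let $\bar Q$ be the quotient of $Q(V(F))$ by the span of the edges of $F$. A \emph{completion} of $F$ is a family of walks in $G$, with endpoints in $V(F)$, that forms a basis of $\bar Q$. The next proposition adapts the greedy algorithms of~\cite{EW,CdV10}.

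\begin{proposition}\label{P:completion}
In $O(n\log n)$ time, we can compute a reduced cut graph whose weight is at most $w(F)$ plus the minimum total weight of a completion of $F$.
\end{proposition}
\begin{proof}
Compute a shortest-path forest $\Phi$ rooted at $V(F)$, and let $d(v)$ be the distance from $v$ to $V(F)$. For an edge $e=uv$ outside $F\cup\Phi$, let $P_e$ be the walk formed by $e$ and the paths of $\Phi$ from $u$ and $v$ to $V(F)$. Its weight is $\ell(e)=d(u)+w(e)+d(v)$.

Let $P$ be any walk with endpoints in $V(F)$. In $\bar Q$, it equals the sum of the $P_e$ over its edges $e$ outside $F\cup\Phi$. Indeed, up to edges of $F$, the difference is a chain of $\Phi$ with boundary in $V(F)$, and the only such chain is empty. Moreover, each of these edges satisfies $\ell(e)\le w(P)$. So, for every $\mu$, the $P_e$ of weight at most $\mu$ span all walks of weight at most $\mu$. A minimum-weight basis of $\bar Q$ chosen among the $P_e$ is therefore a minimum-weight completion.

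The space $Q(V)$ is the direct sum of $Q(V(F))$ and the span of $\Phi$, and $e$ equals $P_e$ modulo $\Phi$. Thus $(P_e)_{e\in Y}$ is a basis of $\bar Q$ if and only if $F\cup\Phi\cup Y$ is a basis of $Q(V)$, that is, the complement of a spanning tree of $G^*$. We find the best $Y$ by computing a maximum spanning tree, for the weights $\ell$, in $G^*$ minus the edges dual to $F\cup\Phi$.

Finally, we prune the cut graph $F\cup\Phi\cup Y$. This removes every edge of $\Phi$ that is on no walk $P_e$ with $e\in Y$. What remains has weight at most $w(F)+\sum_{e\in Y}\ell(e)$.
\end{proof}

\section{Improving a cut graph}\label{S:round}

In this section $\eps\le1/6$ and $1/\eps$ is an integer. We put
\[ \alpha=\frac{4(1+\eps)}{(1-\eps)(1-3\eps)}=4+O(\eps),\qquad I=1+\bigl\lfloor\log_{1+\eps}(n/\eps)\bigr\rfloor . \]
We describe a randomized procedure \textsc{Improve} with the following properties.

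\begin{proposition}\label{P:improve}
Given a reduced cut graph $C$ of weight $W$, \textsc{Improve} computes in time $O(\eps^{-1}n\log(n/\eps))$ a reduced cut graph of weight $W'\le W$ such that
\[ \EE[W-W']\ge\frac{\eps}{32I}\,(W-\alpha\cdot\OPT). \]
\end{proposition}

\subsection{The procedure}

Let $\lambda_i=(1+\eps)^i\,\eps W/n$. The indices $i\ge0$ with $\lambda_i\le W$ are $0,\dots,I-1$.

\begin{enumerate}
\item Choose $i\in\{0,\dots,I-1\}$ and $j\in\{0,\dots,1/\eps-1\}$ uniformly and independently, and put $\lambda=\lambda_i$.
\item On each key path of $C$, mark the points at distance $j\eps\lambda,\ j\eps\lambda+\lambda,\ j\eps\lambda+2\lambda,\dots$ from a fixed end, measured along the path. Subdivide the edges of $G$ so that all marks are vertices. A \emph{cell} is the subpath between two consecutive marks; it has weight exactly $\lambda$.
\item Delete the interior of each cell independently with probability $1/2$. Let $F$ be what remains of $C$.
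\item Apply Proposition~\ref{P:completion} to $F$ in the subdivided graph, and return the result.
\end{enumerate}

Terminals are branch vertices, so they belong to $F$. The new vertices have degree two and are not terminals. Hence a reduced cut graph uses each subdivided edge entirely or not at all, and the output is a subgraph of $G$. There are at most $W/\lambda+n\le n/\eps+n$ marks, which gives the running time.

\subsection{The gain at one scale}

We use the notation of Section~\ref{S:compare}. Let $p_i$ be the number of segments in $N$ of weight at least $(1+\eps)\lambda_i$, and let $q_i$ be the number of links of weight more than $(1-\eps)\lambda_i$.

\begin{lemma}\label{L:scale}
We always have $W'\le W$. Moreover, for every $i$,
\[ \EE[\,W-W'\mid i\,]\ge\frac{\eps}{8}\cdot\eps\lambda_i\,(p_i-q_i). \]
\end{lemma}
\begin{proof}
By Lemma~\ref{L:basic}(a), the edges of $F$ and the deleted cells form a basis of $Q(V(F))$. So the deleted cells are a completion of $F$, and $W'\le W$.

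Call a link \emph{short} if its weight is at most $(1-\eps)\lambda$, and say that it \emph{survives} if both its endpoints are in $F$. Suppose that $r$ short surviving links are independent in $\bar Q$. They can be extended to a completion using deleted cells, and this completion omits $r$ of the cells. By Proposition~\ref{P:completion}, $W'\le W-r\eps\lambda$. It thus suffices to find such links with $\EE[r]\ge\eps(p_i-q_i)/8$. We may assume $p_i>q_i$.

The columns of $M$ are independent. Keep the $p_i$ columns of weight at least $(1+\eps)\lambda$ and discard the $q_i$ rows that are not short. The rank is then at least $p_i-q_i$. Fix a non-singular square submatrix of that order, with set of columns $J_0$. We shrink it in three steps.

\emph{Step 1: the marks.} Let $J_1$ be the set of segments of $J_0$ that contain a cell, and select one such cell in each. Consider a segment of $J_0$, and the first point on it whose distance along its key path is a multiple of $\eps\lambda$. This point is marked with probability $\eps$, and then the cell starting there is contained in the segment. So $\EE|J_1|\ge\eps|J_0|$. The columns $J_1$ are independent, so we can choose a set $R_1$ of rows of the submatrix such that $M[R_1,J_1]$ is square and non-singular.

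\emph{Step 2: the cells with a vertex of $X$ in their interior.} Reveal which of these cells are deleted. This determines which links survive. Each endpoint of a link is interior to at most one cell, so a link survives with probability at least $1/4$. The surviving links of $R_1$ form a set $R_2$ with $\EE|R_2|\ge\EE|J_1|/4$. Choose $J_2\subseteq J_1$ such that $M[R_2,J_2]$ is square and non-singular.

\emph{Step 3: the other cells.} A selected cell lies in a segment, so it has no vertex of $X$ in its interior, and its fate has not yet been revealed. Let $J_3$ be the set of segments of $J_2$ whose selected cell is deleted. Then $\EE|J_3|=\EE|J_2|/2\ge\eps|J_0|/8$, and $M[R_2,J_3]$ has rank $|J_3|$.

Finally, express a surviving link $P$ in the basis of $\bar Q$ formed by the deleted cells. Its coordinate on a cell contained in a segment $s$ is $P_s$, since both numbers record whether the chain of $C$ homologous to $P$ contains that cell. Therefore the links of $R_2$ have rank at least $|J_3|$ in $\bar Q$.
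\end{proof}

\subsection{Summing over the scales}

\begin{proof}[Proof of Proposition~\ref{P:improve}]
We have $\eps\lambda_i=\lambda_{i+1}-\lambda_i$, so sums of these terms telescope. A segment $s\in N$ is counted in $p_i$ when $\lambda_{i+1}\le w(s)$, and it contributes at least $w(s)/(1+\eps)-\lambda_0$ to $\sum_i\eps\lambda_ip_i$. Since $|N|\le n$ and $w(N)\ge W/2$,
\[ \sum_{i<I}\eps\lambda_ip_i\ \ge\ \frac{W}{2(1+\eps)}-\eps W\ \ge\ \frac{1-3\eps}{2}\,W. \]
A link $P$ is counted in $q_i$ when $\lambda_i<w(P)/(1-\eps)$, and it contributes at most $(1+\eps)w(P)/(1-\eps)$ to $\sum_i\eps\lambda_iq_i$. By Corollary~\ref{C:links},
\[ \sum_{i<I}\eps\lambda_iq_i\ \le\ \frac{2(1+\eps)}{1-\eps}\,\OPT=\frac{1-3\eps}{2}\,\alpha\cdot\OPT. \]
Averaging Lemma~\ref{L:scale} over $i$ gives
\[ \EE[W-W']\ge\frac{\eps(1-3\eps)}{16I}\,(W-\alpha\cdot\OPT). \]
As $1-3\eps\ge1/2$, this proves the bound when $W\ge\alpha\cdot\OPT$. Otherwise the bound follows from $W'\le W$.
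\end{proof}

\section{The algorithm}\label{S:alg}

We keep the notation $\eps$, $\alpha$, $I$ of the previous section.

\bigskip\noindent\textsc{Main algorithm}
\begin{enumerate}
\item Compute a reduced cut graph $C$ using Lemma~\ref{L:start}.
\item Repeat $m=\lceil(32I/\eps)\ln(n/\eps)\rceil$ times: replace $C$ by \textsc{Improve}$(C)$.
\item Output $C$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\textbf{Running time.} Since $I=O(\eps^{-1}\log(n/\eps))$, there are $O(\eps^{-2}\log^2(n/\eps))$ rounds. Each takes $O(\eps^{-1}n\log(n/\eps))$ time, for a total of $O(\eps^{-3}n\log^3(n/\eps))$.

\medskip\noindent
\textbf{Correctness and approximation guarantee.} Every round returns a cut graph. Let $W_k$ be its weight after $k$ rounds. By Proposition~\ref{P:improve},
\[ \EE[W_{k+1}]-\alpha\cdot\OPT\le\Bigl(1-\frac{\eps}{32I}\Bigr)\bigl(\EE[W_k]-\alpha\cdot\OPT\bigr). \]
As $W_0\le n\cdot\OPT$, we obtain $\EE[W_m]\le(\alpha+\eps)\OPT=(4+O(\eps))\OPT$. Dividing $\eps$ by a constant finishes the proof.
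\end{proof}

\section{Exchanging trees instead of paths}\label{S:two}

One factor of two in Theorem~\ref{T:main} comes from replacing pieces by links. In this section we avoid it by inserting small Steiner trees.

Fix an integer $k\ge2$ and put $\delta=1/\lfloor\log_2k\rfloor$. Cutting $S$ along a reduced cut graph $C$ gives a planar graph $G_C$ drawn in a closed disk. Its boundary consists of two copies of each edge of $C$. We call its boundary vertices \emph{corners}.

A \emph{move} is given by at most $k$ corners and at most $k-1$ subpaths of key paths of $C$. To perform it, delete the edges of these subpaths from $C$, and add the image in $G$ of a minimum Steiner tree of the corners in $G_C$. If the resulting graph contains a cut graph, the move is \emph{valid} and returns a reduced one.

There are $n^{O(k)}$ moves. For fixed $k$, each takes polynomial time: the Steiner tree is computed as in~\cite{DW}, and validity is tested by Gaussian elimination in each component, using Lemma~\ref{L:basic}.

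\begin{proposition}\label{P:move}
If $w(C)>2(1+\delta)\OPT$, then some valid move decreases the weight by at least
\[ \frac{w(C)-2(1+\delta)\OPT}{2n}. \]
\end{proposition}

The proof uses the following form of a theorem of Borchers and Du.

\begin{theorem}[\cite{BD}]\label{T:BD}
Every edge-weighted tree $K$ has a family of subtrees, of total weight at most $(1+\delta)w(K)$, with the following properties. Each subtree has at most $k$ leaves, all of which are leaves of $K$, and the leaf sets form a connected hypergraph on the leaves of $K$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{P:move}]
Apply Theorem~\ref{T:BD} to each piece of $\CO$. By connectivity of the hypergraph, every leaf-to-leaf path of a piece is a sum of leaf-to-leaf paths of its subtrees. By Proposition~\ref{P:compare}, we can thus choose a set $B$ of $|N|$ leaf-to-leaf paths of subtrees such that the matrix $A=(P_s)_{P\in B,\,s\in N}$ is non-singular.

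Group these paths by subtree, obtaining non-empty sets $B_1,\dots,B_m$ that come from subtrees $K_1,\dots,K_m$. We have $m\le n$. Also $|B_i|\le k-1$, since the leaf-to-leaf paths of $K_i$ span a space of dimension at most $k-1$.

Expand $\det A$ along the blocks of rows $B_1,\dots,B_m$. Some term of this Laplace expansion is non-zero, so there is a partition $N=N_1\cup\dots\cup N_m$ such that every $A[B_i,N_i]$ is square and non-singular. (This is the linear case of the exchange theorem of Greene and Magnanti~\cite{GM}.) Consequently, for each $i$, replacing $N_i$ by $B_i$ in the basis of segments gives another basis of $Q(U)$.

Each piece is an edge of $C$ or meets $C$ only at its leaves. So $K_i$ lifts to a connected subgraph of $G_C$ in which its leaves are corners. Consider the move given by these corners and the segments of $N_i$, and let $K_i'$ be the Steiner tree that it computes. Then $w(K_i')\le w(K_i)$. Two walks in the disk with the same endpoints are homologous, so every path of $B_i$ is homologous to a path of $K_i'$ between corners. These paths and the segments outside $N_i$ span $Q(U)$. By Lemma~\ref{L:basic}(b), the move is valid, and it decreases the weight by at least $w(N_i)-w(K_i)$.

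Summed over the $m\le n$ moves, these quantities are at least $w(C)/2-(1+\delta)\OPT$. One of the moves achieves the average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:two}]
Assume $\eps<1$ and take $k=2^{\lceil4/\eps\rceil}$, so that $\delta\le\eps/4$. Start from Lemma~\ref{L:start}, and perform a best improving move $\lceil2n\ln(2n/\eps)\rceil$ times, or until there is none. By Proposition~\ref{P:move}, each step multiplies the excess over $2(1+\delta)\OPT$ by at most $1-1/(2n)$, as long as this excess is positive. The final weight is at most $2(1+\delta)\OPT+(\eps/2)\OPT\le(2+\eps)\OPT$.
\end{proof}

\section{Hardness of approximation}\label{S:hard}

\subsection{Cut graphs}

\begin{proof}[Proof of Theorem~\ref{T:apx}]
We reduce from minimum vertex cover in connected cubic graphs, which is APX-hard~\cite{AK}. Let $\Gamma_0$ be such a graph, with $\nu$ vertices and vertex cover number $\tau\ge\nu/2$.

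Double every edge of $\Gamma_0$ to obtain $\Gamma$, and embed $\Gamma$ cellularly on an orientable surface using any rotation system. If there are $f$ faces, the Euler genus is $g=2\nu+2-f$. Place a terminal in each face and join it to each corner of that face. These new edges, with unit weights, form the graph $G$. Its faces are quadrilaterals, one for each edge of $\Gamma$. By Lemma~\ref{L:basic}(a), a cut graph with vertex set $T\cup Y$, where $Y\subseteq V(\Gamma)$, has
\[ f+|Y|-1+g=2\nu+1+|Y| \]
edges. We claim that such a cut graph exists if and only if $Y$ is a vertex cover of $\Gamma_0$.

Suppose that it exists and that some edge of $\Gamma_0$ is not covered. The two copies of this edge form a cycle of $\Gamma$ disjoint from the cut graph. This cycle bounds a disk that is also disjoint from the cut graph. But that disk contains a face of $\Gamma$, and hence a terminal, a contradiction.

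Conversely, let $Y$ be a vertex cover. Each quadrilateral has at most one vertex outside $T\cup Y$. So each face of $G[T\cup Y]$ is either a quadrilateral or the union of the six quadrilaterals around an omitted vertex, and in both cases it is an open disk. Thus $G[T\cup Y]$ is cellularly embedded, and removing the edges of a dual spanning tree gives the desired cut graph.

It remains to get rid of the terminals. In one corner of each terminal, insert two interleaved loops of unit weight. This adds a handle, and each new loop appears twice on the boundary of one face, so the face boundaries are unchanged as chains. By Lemma~\ref{L:basic}(a), the cut graphs of the new graph, without terminals, are exactly the cut graphs of $(G,T)$ with the $2f$ loops added.

The new optimum is $2\nu+1+2f+\tau$, which is at most $18\tau$ because $f\le2\nu+2$. A $(1+\eta)$-approximate cut graph therefore yields a vertex cover of size at most $(1+18\eta)\tau$.
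\end{proof}

\subsection{Planar multicuts}

The reduction glues many copies of a gadget at one vertex, as in the reduction from vertex cover to stars~\cite{GVY}. Gluing at a vertex is also the source of the flow--cut gaps above two found by Kalantarzadeh and Kumar~\cite{KK}. To obtain hardness rather than a gap, we need a gadget whose fractional solution is an average of true multicuts. We use the following result.

\begin{theorem}[Bansal and Khot~\cite{BK}]\label{T:BK}
Assume the Unique Games Conjecture, and let $\eta>0$. Given a graph, it is NP-hard to distinguish the case where it has two disjoint independent sets, each with a fraction at least $1/2-\eta$ of the vertices, from the case where every independent set has a fraction at most $\eta$.
\end{theorem}

The gadget has a root $r$ and vertices $m_i,s_i,v_i,t_i$ for $i\in\{1,2,3\}$, with indices modulo three. For each $i$, it has an edge $rm_i$ of weight $3$, a path $s_i\,m_i\,v_i\,m_{i+1}\,t_i$ of four edges of weight $1$, and the terminal pair $\{s_i,t_i\}$. It is a subdivision of $K_4$ with pendant edges, and its total weight is $21$. We call the nine vertices $s_i,v_i,t_i$ \emph{outer}.

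\begin{lemma}\label{L:gadget}\leavevmode
\begin{enumerate}
\item[(a)] The gadget has four multicuts, of average weight $21/4$, such that each outer vertex is separated from $r$ by exactly two of them.
\item[(b)] A multicut that separates all outer vertices from $r$ has weight at least $11$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $F_0=\{s_1m_1,s_2m_2,s_3m_3\}$, of weight $3$. For $i\in\{1,2,3\}$, let
\[ F_i=\{rm_i,\ v_im_{i+1},\ m_{i-1}v_{i-1},\ m_{i+2}t_{i+1}\}, \]
of weight $6$. The set $F_i$ cuts off from $r$ the two components $\{m_i,s_i,v_i,v_{i-1},t_{i-1}\}$ and $\{t_{i+1}\}$. All four sets are multicuts. The vertex $s_i$ is cut off by $F_0$ and $F_i$, the vertex $v_i$ by $F_i$ and $F_{i+1}$, and the vertex $t_i$ by $F_{i-1}$ and $F_{i+1}$.

(b) If $m_i$ remains connected to $r$, its four unit edges are deleted. Otherwise $rm_i$ is deleted. If neither $m_i$ nor $m_{i+1}$ is connected to $r$, an additional edge is deleted on the path from $s_i$ to $t_i$. When $0$, $1$, $2$, or $3$ of the $m_i$ remain connected to $r$, the weight is therefore at least $9+3$, $4+6+1$, $8+3$, or $12$, respectively.
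\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:multicut}]
Index the four multicuts of Lemma~\ref{L:gadget}(a) by $\ZZ^2$. Any two elements of $\ZZ^2$ form an affine line. So for each outer vertex $u$ there is a coordinate $c(u)\in\{1,2\}$ such that flipping this coordinate always changes whether $u$ is separated from $r$.

Let $\Gamma$ be an instance of Theorem~\ref{T:BK}, with vertex set $Z$. Take one copy of the gadget, with its terminal pairs, for each $z\in Z^2$, and identify all the roots. The resulting graph is planar and has treewidth three. For each outer vertex $u$, make the copies of $u$ at $z$ and $z'$ a terminal pair whenever $z$ and $z'$ are adjacent in $\Gamma$ in coordinate $c(u)$ and equal in the other coordinate.

In the first case of Theorem~\ref{T:BK}, shrink the two independent sets to the same size and color them $0$ and $1$. In a copy whose two coordinates are colored, use the multicut indexed by the pair of colors. In the other copies, which form a fraction at most $4\eta$, delete all edges. In each new terminal pair, at least one vertex is separated from $r$, and distinct copies meet only at $r$. This is thus a multicut, of weight at most $(21/4+84\eta)|Z|^2$.

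In the second case, consider any multicut. Fix an outer vertex $u$ and the coordinate other than $c(u)$. The values of coordinate $c(u)$ for which $u$ remains connected to $r$ form an independent set of $\Gamma$. So $u$ is connected to $r$ in a fraction at most $\eta$ of the copies. Lemma~\ref{L:gadget}(b) then applies to a fraction at least $1-9\eta$ of the copies, and the weight is at least $11(1-9\eta)|Z|^2$.

The ratio between the two bounds tends to $44/21$ as $\eta$ tends to zero.
\end{proof}

\end{document}
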